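\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\tr}{\operatorname{tr}}

\title{Fully Dynamic Counting of 4-Cycles in General Graphs\\ in $O(m^{0.547})$ Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of maintaining the exact number of $4$-cycles in a graph whose edges are inserted and deleted over time.

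Hanauer, Henzinger, and Hua (SAND 22) solved this problem in $O(m^{2/3})$ time per update. Assadi and Shah (PODS 25) lowered the exponent to $0.6569$ with fast matrix multiplication. Their analysis gives at best $11/17\approx0.647$ with the recent bound $\omega\le 9/4$, and it would give $5/8$ if $\omega$ were $2$. The OMv conjecture rules out exponents below $1/2$.

We give a deterministic algorithm with worst-case update time $O(m^{0.547})$. In terms of the square matrix multiplication exponent alone, its update time is $O(m^{1-1/\omega+\eps})$ for every $\eps>0$. Thus every bound $\omega<3$ gives a polynomial improvement over $m^{2/3}$, where previously $\omega<2.5$ was needed. We also show that $2/3$ is the optimal exponent for combinatorial algorithms under the combinatorial $4$-clique conjecture, a possibility that Assadi and Shah left open.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

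This paper is about counting $4$-cycles in a fully dynamic graph. The graph is initially empty, and each update inserts or deletes one edge. After each update, the algorithm reports the exact number of (not necessarily induced) $4$-cycles. We measure the worst-case time of an update as a function of the current number of edges $m$.

The problem is also a basic case of incremental view maintenance in databases. Four binary relations $A(L_1,L_2)$, $B(L_2,L_3)$, $C(L_3,L_4)$, $D(L_4,L_1)$ form a \textbf{$4$-layered graph}, with a vertex for each attribute value and an edge for each tuple. The size of their join is the number of $4$-cycles that visit all four layers.

For triangles, $O(\sqrt m)$ amortized update time is achievable~\cite{KNN20}, and the exponent is optimal under the Online Matrix-Vector (OMv) conjecture~\cite{HKNS15}. For $4$-cycles, Hanauer, Henzinger, and Hua~\cite{HHH22} obtained $O(m^{2/3})$. Assadi and Shah~\cite{AS25} then showed that fast matrix multiplication gives worst-case update time $O(m^{2/3-\eps})$, which to our knowledge is the best previous result. Their constraints require
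\[
\eps\le\frac{5-2\omega}{6\omega+12},
\]
where $\omega$ is the exponent of square matrix multiplication. So they gain nothing unless $\omega<2.5$, and even the recent bound $\omega\le9/4$~\cite{Ope26a} only allows $\eps\le1/51$. Most of the gap between $1/2$ and $2/3$ is left, which leads us to ask:
\begin{quote}
Question: How close to $\sqrt m$ can fast matrix multiplication bring the update time for $4$-cycles?
\end{quote}

We remove more than two thirds of the remaining gap in the exponent. Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix. Let $\tau^*$ be the unique solution of $\omega(1,\tau,1)=2\tau$, and put
\[
\rho=\frac{\tau^*}{1+\tau^*}.
\]

\begin{theorem}\label{thm:general}
For every constant $\eps>0$, a deterministic algorithm maintains the number of $4$-cycles of a fully dynamic simple graph in $O(m^{\rho+\eps})$ worst-case time per update, where $m$ is the current number of edges. The exponent satisfies
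\[
\rho\le 1-\frac1\omega\qquad\text{and}\qquad \rho\le\frac{1+2\sqrt2}{7}<0.54692 .
\]
\end{theorem}

The numerical bound uses the rectangular extension of~\cite{Ope26a} due to Uzna\'nski~\cite{Uzn26}, stated below as Proposition~\ref{prop:rect}. The improvement over~\cite{AS25} does not depend on these recent results, as Table~\ref{tab:compare} shows. In fact, our exponent with Strassen's algorithm is smaller than the previous exponent with $\omega=9/4$.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|c|}
\hline
\textbf{Matrix multiplication bound} & \textbf{\cite{AS25}} & \textbf{Theorem~\ref{thm:general}}\\
\hline\hline
$\omega\le\log_2 7$ \cite{Str69} & no gain over $2/3$ & $0.6438$\\
$\omega\le2.371339$ \cite{ADV25} & $0.6569$ & $0.5783$\\
$\omega\le9/4$ \cite{Ope26a} & $0.6471$ & $0.5556$\\
$\omega\le9/4$ and rectangular bounds \cite{Uzn26} & $0.6471$ & $\mathbf{0.5470}$\\
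\hline
\end{tabular}
\caption{Exponents of the update time, rounded up.}
\label{tab:compare}
\end{table}

We derive Theorem~\ref{thm:general} from the corresponding statement for joins.

\begin{theorem}\label{thm:layered}
For every constant $\eps>0$, a deterministic algorithm maintains the number of layered $4$-cycles of a fully dynamic $4$-layered graph in $O(m^{\rho+\eps})$ worst-case time per update, where $m$ is the current number of edges.
\end{theorem}

\paragraph{Lower Bounds.}
Under the OMv conjecture, no algorithm has update time $O(m^{1/2-\gamma})$ for a constant $\gamma>0$~\cite{HKNS15,HHH22}. Our bound $1-1/\omega$ meets this at $\omega=2$, where~\cite{AS25} gives $5/8$. However, a recent preprint~\cite{Ope26b} announces that $\omega=9/4$. We do not close the gap between $1/2$ and $0.547$.

At the other extreme, $\omega=3$, our bound is $2/3$. Assadi and Shah left open whether this exponent is optimal for \emph{combinatorial} algorithms, in the usual informal sense of algorithms that avoid fast matrix multiplication. The combinatorial $4$-clique conjecture says that such algorithms need $n^{4-o(1)}$ time to detect a $4$-clique in an $n$-vertex graph. A reduction of Jin and Xu~\cite{JX22} for subgraph connectivity adapts directly to give the following.

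\begin{theorem}\label{thm:lower}
Under the combinatorial $4$-clique conjecture, no combinatorial algorithm maintains the number of $4$-cycles of a fully dynamic graph in $O(m^{2/3-\gamma})$ amortized time per update, for any constant $\gamma>0$. The same holds for layered $4$-cycles.
\end{theorem}

\subsection*{Our Techniques}

The cycles through an updated edge correspond to the $3$-paths between its endpoints. So the task is to report an entry $(ABC)[u,v]$ while $A$, $B$ and $C$ change. Let $T\ge\sqrt m$ be the time we allow per operation, and let $h=m/T$. Within this time we can scan the neighbors of a vertex of degree at most $T$. We can also scan all $O(h)$ vertices of larger degree.

\paragraph{Algorithms of Previous Work.}
These scans, together with tables of $2$-path counts as in~\cite{HHH22}, handle all but two kinds of $3$-paths. In the first kind, the endpoints have large degree and the middle vertices have small degree. In the second kind it is the other way around. Assadi and Shah~\cite{AS25} attack both by dividing the updates into phases and multiplying the matrices of old edges in the background. These matrices have dimension at least $m^{2/3}$, which is the source of the condition $\omega<2.5$. It also forces the phases to be long, and most paths that mix old and new edges are then handled by enumerating pairs of vertices.

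\paragraph{Our Algorithm.}
Every product we compute has two of its three dimensions bounded by $O(h)$.

Paths of the first kind are counted by an $h\times h$ matrix. An update to \emph{any} of $A,B,C$ changes this matrix by a rank-one term that can be written down in about $h$ steps. We buffer $T$ such terms and add them with one $h\times T\times h$ product, as is done in dynamic transitive closure~\cite{DI00,San04}. This is affordable if the product takes time $T^2$, and that condition defines $\rho$. The same condition is one of the constraints in the warm-up of~\cite{AS25}, where $A$ and $C$ are fixed. We show that it is the only constraint needed for the whole problem.

The main new step concerns paths of the second kind, where $B$ is $h\times h$. Suppose that $u$ has degree about $d\le h$ and $v$ has degree at most $d$. View a batch of $p$ updates to $B$ as a bipartite graph, and repeatedly remove vertices of degree at most $T/d$. The removed edges need no preprocessing, because a query looks at $2d$ vertices and each was removed with at most $T/d$ edges. The remaining \textbf{core} has only $O(pd/T)$ vertices. We multiply it by the $O(m/d)$ rows of $A$ that have degree about $d$. The two occurrences of $d$ cancel, and the product costs $\Ot(pT)$ for every $d$ and every batch size $p$.

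Since all batch sizes are affordable, we can use phases of all lengths $1,2,4,\dots$ at once and cover the history of $B$ by logarithmically many of them. This is the logarithmic method of~\cite{BS80,OvL81}. Finally, we avoid moving vertices between degree classes. Each middle vertex gets two copies with permanent classes, and its edges are shifted gradually from one copy to the other.

\paragraph{Related Work.}
Removing vertices of small degree is a classical tool in static graph algorithms~\cite{MB83,CN85}. Degree thresholds are combined with fast matrix multiplication for static cycle problems in~\cite{AYZ97,YZ04} and for general queries in~\cite{AHS25}. In the dynamic setting, \cite{HLS22} proves average-case lower bounds for subgraph counting, and \cite{HHHS26} studies triangles and $4$-vertex patterns in theory and practice. For recent work on maintaining more general queries, see~\cite{ACD26,WH26}. Alman and Vassilevska Williams~\cite{AV26} give a data structure for entries of a thin matrix product that beats both multiplying and waiting for the query. Our bottleneck product $h\times T\times h$ is not thin, and we do not know whether their ideas help there.

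\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

A \textbf{$4$-layered graph} has disjoint vertex sets $L_1,\dots,L_4$. Its edges are described by four $0/1$ matrices $A,B,C,D$, indexed by $L_1\times L_2$, $L_2\times L_3$, $L_3\times L_4$ and $L_4\times L_1$. A \textbf{layered $4$-cycle} has one vertex in each layer, so there are $\tr(ABCD)$ of them. A \textbf{wedge} is a path with two edges. We write $X[u,x]$, $X[u,\cdot]$ and $X[\cdot,x]$ for an entry, a row and a column of a matrix $X$. Logarithms are in base $2$.

We work on a word RAM in which a vertex name fits in a word. All matrices, lists and arrays are kept in balanced search trees. They need no initialization, and a discarded one is recycled a node at a time. A matrix stores its nonzero entries both by row and by column. We can therefore access an entry in logarithmic time, and list the nonzero entries of a row or column in logarithmic time each.

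\paragraph{Fast Matrix Multiplication.}
An \emph{$a\times b\times c$ product} is the product of an $a\times b$ matrix and a $b\times c$ matrix. We use three standard facts about $\omega(a,b,c)$ (see~\cite{BCS97}). It is symmetric in its arguments, it is the same over $\mathbb Q$ and $\mathbb C$, and every larger exponent is attained by applying one fixed bilinear algorithm recursively. The recursion has logarithmic depth. After clearing the denominators of the fixed algorithm, it therefore multiplies integer matrices exactly and lengthens the numbers by only logarithmically many bits.

The next result is used only for the numerical value in Theorem~\ref{thm:general}.

\begin{proposition}[{\cite[Corollary 1.2]{Uzn26}}; see also \cite{ABZ26}]\label{prop:rect}
In characteristic zero, $\omega(1,k,1)\le1+k+\frac1{4k}$ for every $k\ge1/2$.
\end{proposition}

Throughout the paper, $\tau\in(1,2]$ is a fixed rational number that satisfies the constraint
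\begin{equation}\label{eq:constraint}
\boxed{\ \omega(1,\tau,1)<2\tau.\ }
\end{equation}
Appendix~\ref{app:constraint} shows that $1\le\tau^*<2$ and that every $\tau>\tau^*$ satisfies~\eqref{eq:constraint}.

\begin{claim}\label{clm:mm}
For integers $k\ge1$ and $r\ge k^\tau$, a $k\times r\times k$ product and an $r\times k\times k$ product each take $O(rk^\tau)$ arithmetic operations.
\end{claim}
\begin{proof}
Cut the dimension $r$ into $O(r/k^\tau)$ blocks of length at most $\lceil k^\tau\rceil$. By~\eqref{eq:constraint} and symmetry, each block product takes $O(k^{2\tau})$ operations. For the first shape we also add up the results, at a cost of $k^2\le k^{2\tau}$ per block.
\end{proof}

\subsection{Equivalent Queries}\label{sec:equiv}

Adding $\sigma\in\{+1,-1\}$ to $D[v,u]$ changes $\tr(ABCD)$ by $\sigma\cdot(ABC)[u,v]$. The trace is invariant under cyclic shifts, so the other three matrices behave in the same way. As in~\cite{AS25}, it therefore suffices to run four copies of an algorithm for the following problem, one each for $ABC$, $BCD$, $CDA$ and $DAB$.
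\begin{quote}
\textbf{The path problem.} The integer matrices $A,B,C$ are initially zero. An \emph{update} adds $+1$ or $-1$ to one entry of one matrix. A \emph{query} $(u,v)\in L_1\times L_4$ asks for $(ABC)[u,v]$.
\end{quote}
Also following~\cite{AS25}, we view a deletion as a new edge of weight $-1$. A matrix is then the sum of its updates, and any partition of the updates writes it as a sum of matrices. An insertion and the matching deletion may fall into different parts. The \textbf{load} of a vertex is the number of updates so far that are incident on it. Loads never decrease.

\section{Warm-up: When $B$ is Fixed}\label{sec:warmup}

We begin with the case where the middle layers are small and $B$ does not change. The main algorithm applies this case to batches of updates to $B$.

\subsection{Setup}

We make the following assumption until Section~\ref{sec:rebuild}.

\begin{assumption}\label{asm:budget}
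The algorithm is given a \textbf{budget} $M$ in advance, and there are at most $M$ updates in total.
\end{assumption}

Queries do not count toward the budget. Let $h$ be the smallest power of two with $h^{1+\tau}\ge M$, and let $T=\lceil h^\tau\rceil$. Then
\begin{equation}\label{eq:params}
h\le h^\tau\le T,\qquad M\le hT,\qquad T=O\big(M^{\tau/(1+\tau)}\big).
\end{equation}
All numbers we compute have $O(\log M)$ bits, and $\Ot(\cdot)$ hides factors polylogarithmic in $M$.

\begin{definition}\label{def:bounded}
Let $d$ be a power of two with $1\le d\le h$. The pair $(A,C)$ is \textbf{$d$-bounded} if
\begin{itemize}
\item at all times, each row of $A$ and each column of $C$ has at most $d$ nonzero entries, and
\item at most $R:=2hT/d$ rows of $A$ ever receive an update.
\end{itemize}
\end{definition}

The number of nonzero columns of $C$ is not restricted. In the next lemma, $A$, $C$ and the list of updated rows of $A$ are stored outside the data structure, which only reads them.

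\begin{lemma}\label{lem:warmup}
Suppose that $|L_2|,|L_3|\le h$ and that $(A,C)$ is $d$-bounded. Given a fixed matrix $B$ as a list of at most $p$ updates, where $p\ge1$, we can build in $\Ot(pT)$ time a data structure that handles each later update to $A$ or $C$ in $\Ot(h)$ time and each query in $\Ot(T)$ time.
\end{lemma}

\paragraph{High Level Idea.}
When $p$ is small, we have no time to compute $AB$ or even to read $A$. We multiply $A$ only by the part of $B$ that is too dense to inspect during a query. Because this part is dense, it has few vertices, and so the product is cheap.

\subsection{Data Structures}

View the nonzero entries of $B$ as the weighted edges of a bipartite graph, ignoring isolated vertices. As long as some vertex has at most $T/d$ remaining edges, remove it together with these edges. We say that the vertex \textbf{owns} them. Let $F$ be the matrix of the removed edges, and let $K$, the \textbf{core}, be the matrix of the remaining ones. Then $B=F+K$, each edge of $F$ is owned by exactly one of its endpoints, and no vertex owns more than $T/d$ edges.

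We store the list of edges owned by each vertex, the matrix $K$, and the product
\[
W=A\cdot K .
\]

\begin{claim}\label{clm:build}
These data structures can be built in $\Ot(pT)$ time.
\end{claim}
\begin{proof}
The removal process takes $\Ot(p)$ time, using a queue of removable vertices. Let $k$ be the number of vertices that remain. If $k=0$, then $W=0$ and we are done. Otherwise each remaining vertex has more than $T/d$ edges in $K$, and $K$ has at most $p$ edges. Hence
\[
k\le \frac{2pd}{T}\qquad\text{and}\qquad k\le2h .
\]
Only the updated rows of $A$ and the columns indexed by remaining vertices affect $W$. We read this submatrix in $\Ot(Rk)$ time. Since $\tau\le2$ and $d\le h$, we have $k^\tau\le4T\le2R$. We pad with zeros to a $2R\times k\times k$ product and apply Claim~\ref{clm:mm}. The total time is $\Ot(Rk^\tau)$, and
\[
Rk^\tau=R\cdot k\cdot k^{\tau-1}\le\frac{2hT}{d}\cdot\frac{2pd}{T}\cdot(2h)^{\tau-1}\le 8p\,h^\tau\le8pT.\qedhere
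\]
\end{proof}

\begin{claim}\label{clm:warm-update}
An update to $A$ or $C$ takes $\Ot(h)$ time.
\end{claim}
\begin{proof}
When $\sigma$ is added to $A[u,x]$, we add $\sigma K[x,\cdot]$ to $W[u,\cdot]$. This touches at most $h$ entries. Nothing we store depends on $C$.
\end{proof}

\subsection{Queries}

\begin{claim}\label{clm:warm-query}
A query $(u,v)$ takes $\Ot(T)$ time.
\end{claim}
\begin{proof}
Let $N_u=\{x:A[u,x]\ne0\}$ and $N_v=\{y:C[y,v]\ne0\}$. Both sets have size at most $d$, and
\[
(ABC)[u,v]=\sum_{y\in N_v}W[u,y]\,C[y,v]+\sum_{(x,y):\,F[x,y]\neq0}A[u,x]\,F[x,y]\,C[y,v].
\]
The first sum has at most $d\le T$ terms. A nonzero term of the second sum has $x\in N_u$ and $y\in N_v$, so the owner of $(x,y)$ lies in $N_u\cup N_v$. Scanning the edges owned by these vertices finds each such term exactly once. The scan visits at most $2d\cdot T/d=2T$ edges.
\end{proof}

Lemma~\ref{lem:warmup} follows from Claims~\ref{clm:build}, \ref{clm:warm-update} and~\ref{clm:warm-query}.

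\section{Setup for the Main Algorithm}\label{sec:setup}

We return to the full path problem, with $h$ and $T$ as in~\eqref{eq:params}. We classify the vertices of the middle layers. In the outer layers, we classify the updates instead.

\begin{assumption}\label{asm:classes}
Each vertex of $L_2\cup L_3$ comes with a permanent label, \textbf{sparse} ($\sS$) or \textbf{dense} ($\sD$). The load of a sparse vertex never exceeds $36T$. In each of $L_2$ and $L_3$, at most $h$ dense vertices ever receive an update.
\end{assumption}

We ignore vertices that never receive an update, and we keep lists of the dense vertices seen so far. Superscripts restrict the rows and columns of a matrix to a class, with $*$ meaning no restriction. For example, $B^{\sS\sD}$ consists of the edges between sparse vertices of $L_2$ and dense vertices of $L_3$.

\paragraph{Updates Next to Sparse Vertices.}
The first $T$ updates in each row of $A^{*\sS}$ form the matrix $A_\lo$, and the later ones form $A_\hi$. Likewise, the first $T$ updates in each column of $C^{\sS*}$ form $C_\lo$, and the later ones form $C_\hi$. Each row of $A_\lo$ and each column of $C_\lo$ has at most $T$ nonzero entries. At most $M/T\le h$ rows of $A_\hi$ ever receive an update, and the same holds for the columns of $C_\hi$.

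\paragraph{Updates Next to Dense Vertices.}
The $s$-th update in a row of $A^{*\sD}$ goes to the matrix $A_i$ with
\[
i=\min\{\lceil\log s\rceil,\ \log h\}.
\]
The $s$-th update in a column of $C^{\sD*}$ goes to $C_i$ by the same rule. We write $A_{<i}=\sum_{j<i}A_j$ and $C_{\le i}=\sum_{j\le i}C_j$.

\begin{claim}\label{clm:bounded}
For $0\le i\le\log h$, the pairs $(A_i,C_{\le i})$ and $(C_i^\top,A_{<i}^\top)$ are $2^i$-bounded.
\end{claim}
\begin{proof}
If $i<\log h$, the matrices $A_0,\dots,A_i$ together receive at most $2^i$ updates in each row. If $i=\log h$, their rows have at most $h=2^i$ nonzero entries by Assumption~\ref{asm:classes}. A row receives an update in $A_i$ only if it receives more than $2^{i-1}$ updates overall. There are at most $2M/2^i\le2hT/2^i$ such rows. The same bounds hold for the columns of $C_0,\dots,C_i$.
\end{proof}

Splitting the paths by the classes of their middle vertices, and then by the parts just defined, gives
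\begin{equation}\label{eq:split}
\begin{aligned}
ABC={}&(A^{*\sS}B^{\sS\sD})\,C^{\sD*}+A^{*\sD}\,(B^{\sD\sS}C^{\sS*})\\
&+A_\lo\,(B^{\sS\sS}C^{\sS*})+(A_\hi B^{\sS\sS})\,C_\lo+A_\hi B^{\sS\sS}C_\hi\\
&+\sum_{i=0}^{\log h}\big(A_iB^{\sD\sD}C_{\le i}+A_{<i}B^{\sD\sD}C_i\big).
\end{aligned}
\end{equation}
The second line equals $A^{*\sS}B^{\sS\sS}C^{\sS*}$, and the third equals $A^{*\sD}B^{\sD\sD}C^{\sD*}$.

\section{Main Algorithm}\label{sec:main}

This section proves the following lemma.

\begin{lemma}\label{lem:main}
Under Assumptions~\ref{asm:budget} and~\ref{asm:classes}, the path problem can be solved in $\Ot(T)$ worst-case time per update and per query.
\end{lemma}

\paragraph{High Level Idea.}
We evaluate each term of~\eqref{eq:split} separately. The first four terms need only tables of wedges. The fifth is a small matrix that undergoes rank-one changes. For the last line, we first extend the warm-up so that $B$ may change.

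\subsection{Phases}\label{sec:phases}

\begin{lemma}\label{lem:phases}
Consider an instance of the path problem with at most $M$ updates, in which $|L_2|,|L_3|\le h$ and $(A,C)$ is $d$-bounded for a given $d$. It can be solved in $\Ot(T)$ worst-case time per update and per query.
\end{lemma}

In this subsection, $A,B,C$ are the matrices of such an instance. Number its updates $1,2,\dots$, and let \emph{time $t$} be the moment after update $t$ has been processed. We keep a log of the updates and a time-stamped list of the values of each entry of $A$. We also list the rows of $A$ in order of their first update. This lets us read $A$ as it was at any past time, with logarithmic overhead.

For $0\le j\le\log M$, a \textbf{phase of level $j$} is an interval $P=(e-p,e]$ of updates, where $p=2^j$ and $e$ is a positive multiple of $p$. Let $B_P$ be the sum of the updates to $B$ in $P$. We call $P$ \textbf{active} at time $t$ if
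\[
e+p\le t<e+4p .
\]

\begin{claim}\label{clm:schedule}
With $\Ot(T)$ worst-case time per update, we can ensure that the data structure of Lemma~\ref{lem:warmup} for $(A,B_P,C)$ is complete and up to date whenever $P$ is active.
\end{claim}
\begin{proof}
Fix $P=(e-p,e]$ with $p\ge2$. The matrix $B_P$ is known at time $e$ and never changes afterwards. We proceed in three stages.
\begin{enumerate}
\item During updates $e+1,\dots,e+p/2$, we build the data structure using $A$ as it was at time $e$. We divide the $\Ot(pT)$ steps evenly among these updates.
\item During update $e+p/2+i$, for $1\le i\le p/2$, we apply the logged updates $e+2i-1$ and $e+2i$ to the data structure, skipping updates to $B$. Both have already arrived because $2i\le p/2+i$. At time $e+p$ the data structure is up to date.
\item From then on we apply updates to $A$ and $C$ as they arrive. At time $e+4p$ we discard the data structure.
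\end{enumerate}
If $p=1$, we build the data structure and bring it up to date during update $e+1$. In all cases, $P$ costs $\Ot(T)$ time during each of the updates $e+1,\dots,e+4p$ and nothing otherwise. Each update thus works on at most four phases per level, and there are $O(\log M)$ levels.
\end{proof}

\begin{claim}\label{clm:cover}
At each time $t\ge1$, the interval $(0,t-1]$ is a disjoint union of active phases, with at most two per level. These phases can be found in $O(\log M)$ time.
\end{claim}
\begin{proof}
Let $t_j=\max\{0,\ 2^j(\lfloor t/2^j\rfloor-1)\}$. Then $t_0=t-1$, and $t_j=0$ once $2^{j+1}>t$. Each $t_j$ is a multiple of $2^j$ with $t_j>t-2^{j+1}$, and if $t_j>0$ then $t_j\le t-2^j$. These inequalities give $t_{j+1}\le t_j$, so the intervals $(t_{j+1},t_j]$ partition $(0,t-1]$.

Suppose that $(t_{j+1},t_j]$ is nonempty. Its endpoints are multiples of $2^j$, and
\[
t-4\cdot2^j<t_{j+1}<t_j\le t-2^j .
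\]
Its length is less than $3\cdot2^j$, so it consists of at most two phases of level $j$. The right endpoint $e$ of each satisfies $t-4\cdot2^j<e\le t-2^j$, which means that the phase is active.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:phases}]
Updates are handled by Claim~\ref{clm:schedule}. At time $0$ all answers are zero. For a query $(u,v)$ at time $t\ge1$, we add up $(AB_PC)[u,v]$ over the $O(\log M)$ phases $P$ of Claim~\ref{clm:cover}. Each value takes $\Ot(T)$ time by Lemma~\ref{lem:warmup}. These phases contain every update except update $t$. If that update added $\sigma$ to $B[x,y]$, we also add $\sigma A[u,x]C[y,v]$. By linearity in $B$, the result is $(ABC)[u,v]$.
\end{proof}

\subsection{Data Structures}

Table~\ref{tab:ds} lists what we maintain, in addition to the matrices of Section~\ref{sec:setup} themselves.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
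\begin{tabular}{|l|l|c|}
\hline
\textbf{Kind} & \textbf{Matrices} & \textbf{Time per entry}\\
\hline\hline
Wedges & $A^{*\sS}B^{\sS\sD}$, \ $B^{\sD\sS}C^{\sS*}$, \ $B^{\sS\sS}C^{\sS*}$, \ $A_\hi B^{\sS\sS}$, \ $B^{\sS\sS}C_\hi$ & $\Ot(1)$\\
\hline
Sparse paths & $Z=A_\hi B^{\sS\sS}C_\hi$ & $\Ot(T)$\\
\hline
Dense paths & $A_iB^{\sD\sD}C_{\le i}$, \ $A_{<i}B^{\sD\sD}C_i$ \ for $0\le i\le\log h$ & $\Ot(T)$\\
\hline
\end{tabular}
\caption{The products that we maintain, and the time needed to read one entry.}
\label{tab:ds}
\end{table}

\paragraph{Data Structures for Wedges.}
These are tables of wedges through sparse vertices, as in~\cite{HHH22,AS25}.

\begin{claim}\label{clm:wedges}
The five wedge tables can be maintained explicitly in $\Ot(T)$ worst-case time per update.
\end{claim}
\begin{proof}
Each table is a product $XY$ whose inner index ranges over sparse vertices. Adding $\sigma$ to $X[a,x]$ adds $\sigma Y[x,\cdot]$ to row $a$ of the table. Adding $\sigma$ to $Y[x,b]$ adds $\sigma X[\cdot,x]$ to column $b$. Since $x$ is sparse, each of these vectors has at most $36T$ nonzero entries.
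\end{proof}

\paragraph{Data Structure for Sparse Paths.}
We number the rows of $A_\hi$ and the columns of $C_\hi$ in order of their first update. This makes $Z$ an $h\times h$ matrix. Rows and columns whose numbers are not yet in use are zero. If $u$ or $v$ has no number, then $Z[u,v]=0$.

\begin{claim}\label{clm:sparse}
With $\Ot(T)$ worst-case time per update, any entry of $Z$ can be computed in $\Ot(T)$ time.
\end{claim}
\begin{proof}
An update of sign $\sigma$ affects at most one of the three factors of $Z$. If it affects one, it changes $Z$ by
\[
\begin{cases}
\sigma\,\mathbf e_u\cdot(B^{\sS\sS}C_\hi)[x,\cdot] & \text{for an update to }A_\hi[u,x],\\
\sigma\,A_\hi[\cdot,x]\cdot C_\hi[y,\cdot] & \text{for an update to }B^{\sS\sS}[x,y],\\
\sigma\,(A_\hi B^{\sS\sS})[\cdot,y]\cdot\mathbf e_v^\top & \text{for an update to }C_\hi[y,v],
\end{cases}
\]
where $\mathbf e_u$ and $\mathbf e_v$ are unit vectors. In each case the change is a term $fg^\top$ with $f,g\in\mathbb Z^h$. We copy $f$ and $g$ from the stored matrices and wedge tables in $\Ot(h)$ time. These copies are never modified, and $Z$ is the sum of all terms recorded so far.

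Group the terms into consecutive \textbf{chunks} of $T$ terms. The sum of a chunk is an $h\times T\times h$ product, which takes $\Ot(Th^\tau)=\Ot(T^2)$ time by Claim~\ref{clm:mm}. While chunk $i$ is being filled, we hold the explicit sum $Z_{\mathrm{old}}$ of chunks $1,\dots,i-2$. In a separate table we compute $Z_{\mathrm{old}}$ plus the sum of chunk $i-1$. This takes $\Ot(T^2+h^2)=\Ot(T^2)$ steps, which we divide evenly among the $T$ arrivals of chunk $i$. When chunk $i$ is full, the new table replaces $Z_{\mathrm{old}}$.

To compute $Z[u,v]$, we add to $Z_{\mathrm{old}}[u,v]$ the values $f[u]g[v]$ of the at most $2T$ terms in chunks $i-1$ and $i$.
\end{proof}

\paragraph{Data Structures for Dense Paths.}
These are copies of the algorithm of Section~\ref{sec:phases}.

\begin{claim}\label{clm:dense}
With $\Ot(T)$ worst-case time per update, any entry of the last line of~\eqref{eq:split} can be computed in $\Ot(T)$ time.
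\end{claim}
\begin{proof}
For each $i$, apply Lemma~\ref{lem:phases} with $d=2^i$ to the two triples
\[
\big(A_i,\ B^{\sD\sD},\ C_{\le i}\big)\qquad\text{and}\qquad\big(C_i^\top,\ (B^{\sD\sD})^\top,\ A_{<i}^\top\big).
\]
Its hypotheses hold by Assumption~\ref{asm:classes} and Claim~\ref{clm:bounded}. To obtain entry $(u,v)$, we query the first copy at $(u,v)$ and the second at $(v,u)$. There are $O(\log M)$ copies in total.
\end{proof}

\subsection{Queries}

\begin{claim}\label{clm:query}
A query $(u,v)$ takes $\Ot(T)$ time.
\end{claim}
\begin{proof}
We evaluate entry $(u,v)$ of every term of~\eqref{eq:split}.

\textbf{Case 1: One sparse and one dense middle vertex.}
For the first term, we sum $(A^{*\sS}B^{\sS\sD})[u,y]\cdot C[y,v]$ over the at most $h$ dense vertices $y\in L_3$. For the second, we sum $A[u,x]\cdot(B^{\sD\sS}C^{\sS*})[x,v]$ over the at most $h$ dense vertices $x\in L_2$.

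\textbf{Case 2: Two sparse middle vertices.}
For the third term, we scan the at most $T$ nonzero entries of $A_\lo[u,\cdot]$ and use the table $B^{\sS\sS}C^{\sS*}$. For the fourth, we scan the at most $T$ nonzero entries of $C_\lo[\cdot,v]$ and use the table $A_\hi B^{\sS\sS}$. The fifth term is given by Claim~\ref{clm:sparse}.

\textbf{Case 3: Two dense middle vertices.}
These terms are given by Claim~\ref{clm:dense}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
When an update arrives, we find the parts it belongs to from the labels and from counters on the rows of $A^{*\sS},A^{*\sD}$ and the columns of $C^{\sS*},C^{\sD*}$. We apply it to these parts in $\Ot(1)$ time. We then update the data structures in $\Ot(T)$ time by Claims~\ref{clm:wedges}, \ref{clm:sparse} and~\ref{clm:dense}. Queries are answered by Claim~\ref{clm:query}.
\end{proof}

\section{Getting Rid of Assumption~\ref{asm:classes}: Two Copies of Each Vertex}\label{sec:copies}

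We now transform an arbitrary sequence of updates into one with permanent labels. The algorithm of Section~\ref{sec:main} is used as a black box.

\begin{lemma}\label{lem:budget-only}
Under Assumption~\ref{asm:budget} alone, the path problem can be solved in $\Ot(M^{\tau/(1+\tau)})$ worst-case time per update and per query.
\end{lemma}

\subsection{Setup}

Let $X$ and $Y$ be two consecutive matrices. We construct matrices $X'$ and $Y'$ in which each vertex $x$ of the shared layer is replaced by a sparse copy $x^\sS$ and a dense copy $x^\sD$. At first only $x^\sS$ is used. As the load of $x$ grows, we give $x^\sD$ a duplicate of all the $Y$-edges of $x$. The two copies are then interchangeable for the $X$-edges, so we can move those one at a time.

Formally, let $\delta_1,\delta_2,\dots$ be the updates to $X$ and $Y$ incident on $x$, in order of arrival. To \emph{send} an update to a copy is to perform it in $X'$ or $Y'$ with $x$ replaced by that copy. When $\delta_s$ arrives, we act according to Table~\ref{tab:copies}.

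\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|p{5.6cm}|}
\hline
\textbf{Load} & \textbf{If in $X$, send to} & \textbf{If in $Y$, send to} & \textbf{In addition}\\
\hline\hline
$s\le T$ & $x^\sS$ & $x^\sS$ & Nothing.\\
\hline
$T<s\le2T$ & $x^\sS$ & $x^\sS$ and $x^\sD$ & If $\delta_{s-T}$ is in $Y$, send it to $x^\sD$.\\
\hline
$2T<s\le4T$ & $x^\sD$ & $x^\sS$ and $x^\sD$ & If $\delta_{s-2T}$ is in $X$, send it to $x^\sD$ and send its negation to $x^\sS$.\\
\hline
$s>4T$ & $x^\sD$ & $x^\sD$ & Nothing.\\
\hline
\end{tabular}
\caption{Processing the $s$-th update $\delta_s$ incident on $x$.}
\label{tab:copies}
\end{table}

\begin{claim}\label{clm:same-product}
After each input update has been processed, $X'Y'=XY$.
\end{claim}
\begin{proof}
Fix a vertex $x$ with current load $s$. Let $a=X[\cdot,x]$ and $b=Y[x,\cdot]$, and let $a^\sS,b^\sS,a^\sD,b^\sD$ be the corresponding columns and rows of its copies.
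\begin{itemize}
\item If $s\le2T$, then $a^\sS=a$, $b^\sS=b$ and $a^\sD=0$.
\item If $2T\le s\le4T$, then every $Y$-update has been sent once to each copy. So $b^\sS=b^\sD=b$, and also $a^\sS+a^\sD=a$.
\item If $s\ge4T$, then every $X$-update among $\delta_1,\dots,\delta_{2T}$ has been moved. So $a^\sS=0$, $a^\sD=a$ and $b^\sD=b$.
\end{itemize}
In each case $a^\sS b^\sS+a^\sD b^\sD=ab$. Summing over $x$ proves the claim.
\end{proof}

\begin{claim}\label{clm:blowup}
The transformation has the following properties.
\begin{enumerate}
\item Each arrival takes $\Ot(1)$ time and triggers at most four output updates.
\item The total number of updates grows by a factor of at most three, as does the load of each vertex outside the shared layer.
\item The load of $x^\sS$ is at most $12T$, and $x^\sD$ receives an update only if the load of $x$ exceeds $T$.
\end{enumerate}
\end{claim}
\begin{proof}
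The first item can be read from Table~\ref{tab:copies}. Over the whole execution, an $X$-update is sent at most three times, counting its negation, and a $Y$-update is sent at most twice. Sending does not change the endpoint outside the shared layer. This gives the second item. For the third, only $\delta_1,\dots,\delta_{4T}$ and their negations are ever sent to $x^\sS$, and nothing is sent to $x^\sD$ while $s\le T$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:budget-only}}

Choose $h$ and $T$ for the budget $9M$, so that $9M\le hT$. Apply the transformation to $(A,B)$ to obtain $(A',B')$. Apply it again to $(B',C)$ to obtain $(B'',C')$. By Claim~\ref{clm:same-product}, after each original update we have
\[
A'B''C'=A'B'C=ABC .
\]
By Claim~\ref{clm:blowup}, each original update triggers at most $16$ updates to $(A',B'',C')$, and there are at most $9M$ of these in total. Sparse copies in $L_3$ have load at most $12T$. Sparse copies in $L_2$ have load at most $12T$ after the first transformation, and hence at most $36T$ after the second. At most $M/T\le h$ dense copies are used in $L_2$, and at most $3M/T\le h$ in $L_3$.

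Thus $(A',B'',C')$ satisfies Assumption~\ref{asm:budget} with budget $9M$, and it satisfies Assumption~\ref{asm:classes}. Lemma~\ref{lem:main} and~\eqref{eq:params} complete the proof.\qed

\section{Getting Rid of Assumption~\ref{asm:budget}: Rebuilding}\label{sec:rebuild}

It remains to replace the budget $M$ by the current number of edges. We use the standard method of rebuilding in the background~\cite{OvL81}.

\begin{proof}[Proof of Theorem~\ref{thm:layered}]
An \emph{instance with budget $M$} consists of four copies of the algorithm of Lemma~\ref{lem:budget-only}, as in Section~\ref{sec:equiv}. An empty instance is created in $\Ot(1)$ time. We keep the number of layered $4$-cycles in a separate counter. After each update, we adjust the counter by one query to an instance that holds the current graph.

Divide the updates into \textbf{epochs}. If epoch $i$ starts with $m_i$ edges, it lasts for $\ell_i=\lfloor m_i/4\rfloor+1$ updates. During epoch $i$, an instance $I_i$ holds the current graph, receives every update, and answers the queries. The first epoch has $m_0=0$ and uses an empty instance with budget $3$.

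At the start of epoch $i$, we create an empty instance $I_{i+1}$ with budget $2m_i+3$. The edges of the graph are kept in two search trees, \emph{waiting} and \emph{copied}. At the start of the epoch all edges are waiting. For each update of the epoch we do the following.
\begin{enumerate}
\item An inserted edge is inserted into $I_{i+1}$ and placed among the copied edges. A deleted edge is removed from its tree, and it is deleted from $I_{i+1}$ if it was copied.
\item Four waiting edges, or all of them if fewer remain, are inserted into $I_{i+1}$ and become copied.
\end{enumerate}
So $I_{i+1}$ always holds exactly the copied edges. Since $4\ell_i>m_i$, no edge is waiting at the end of the epoch, and $I_{i+1}$ then holds the current graph. We discard $I_i$ and exchange the roles of the two trees.

We now check the budget. From $m_{i+1}\le m_i+\ell_i$ we get
\[
\ell_i+\ell_{i+1}\le\Big(\frac{m_i}{4}+1\Big)+\Big(\frac{5m_i}{16}+\frac54\Big)=\frac{9m_i}{16}+\frac94 .
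\]
Hence $I_{i+1}$ receives at most $m_i+\ell_i+\ell_{i+1}\le2m_i+3$ updates in its lifetime. Throughout that lifetime, the graph has $m\ge m_i-\ell_i-\ell_{i+1}\ge 7m_i/16-9/4$ edges. The budget of each instance in use is therefore $O(m+1)$.

Each update causes $O(1)$ operations on two instances. By Lemma~\ref{lem:budget-only}, it takes $m^{\tau/(1+\tau)}$ time up to factors polylogarithmic in $m$. By Claim~\ref{clm:exponent}, we can choose a rational $\tau\in(\tau^*,2]$ that satisfies~\eqref{eq:constraint} and $\tau/(1+\tau)<\rho+\eps$. The worst-case update time is then $O(m^{\rho+\eps})$.
\end{proof}

\section{Extending the Algorithm to General Graphs}\label{sec:general}

A standard identity for closed walks reduces general graphs to layered graphs.

\begin{claim}\label{clm:trace}
Let $G$ be a simple graph with adjacency matrix $X$, with $m$ edges, and with $c_4(G)$ cycles of length $4$. Then
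\[
\tr(X^4)=8\,c_4(G)+2\sum_v\deg(v)^2-2m .
\]
\end{claim}
\begin{proof}
The trace counts the closed walks $(v_1,v_2,v_3,v_4)$, in which consecutive vertices are distinct. There are $\sum_v\deg(v)^2$ such walks with $v_1=v_3$, equally many with $v_2=v_4$, and $2m$ with both equalities. Every other walk has four distinct vertices, and each $4$-cycle gives eight of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply Theorem~\ref{thm:layered} to the layered graph with $A=B=C=D=X$. It has $8m$ edges and $\tr(X^4)$ layered $4$-cycles, and each update to $G$ becomes eight updates to it. An update changes only two degrees, so we can maintain $\sum_v\deg(v)^2$ in logarithmic time. Claim~\ref{clm:trace} then gives $c_4(G)$. The bounds on $\rho$ are proved in Claim~\ref{clm:exponent}.
\end{proof}

\section{A Lower Bound for Combinatorial Algorithms}\label{sec:lower}

The following reduction is modeled on the one for $st$-subgraph connectivity in~\cite[Theorem 1.6]{JX22}. It uses no matrix multiplication, so it implies Theorem~\ref{thm:lower}.

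\begin{lemma}\label{lem:lower}
Let $0<\gamma\le2/3$. Suppose that the number of $4$-cycles, or of layered $4$-cycles, can be maintained in total time $O(s\,m^{2/3-\gamma})$ over any $s$ updates during which the graph has at most $m$ edges. Then a $4$-clique in an $n$-vertex graph can be detected in $O(n^{4-3\gamma/2})$ time.
\end{lemma}
\begin{proof}
We first reduce to the layered case. A $4$-cycle in a layered graph is layered if and only if it uses an edge from each of $A,B,C,D$. For $J\subseteq\{A,B,C,D\}$, let $G_J$ consist of the edges of the matrices in $J$. By inclusion--exclusion, the number of layered $4$-cycles is $\sum_J(-1)^{4-|J|}c_4(G_J)$. So $16$ copies of an algorithm for general graphs maintain the layered count.

Now let $H$ be a graph on $n$ vertices. Partition $V(H)$ into $O(\sqrt n)$ groups of size $O(\sqrt n)$. For each ordered pair $(U,U')$ of groups, possibly equal, we use a layered graph whose layers are disjoint copies of $U$, $V(H)$, $V(H)$ and $U'$. We set $A[u,x]=1$ if $ux\in E(H)$, and $C[x,v]=1$ if $xv\in E(H)$. This takes $O(n^{3/2})$ insertions. Then, for each $w\in V(H)$, we do the following.
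\begin{enumerate}
\item Set $B[x,x]=1$ for each neighbor $x$ of $w$.
\item Set $D[v,u]=1$ for each $u\in U$ and $v\in U'$ such that $u,v,w$ form a triangle in $H$.
\item Read the count, and delete the edges inserted in steps 1 and 2.
\end{enumerate}
The count is positive exactly when $H$ has a $4$-clique $\{u,v,w,x\}$ with $u\in U$ and $v\in U'$. Hence some count is positive if and only if $H$ has a $4$-clique.

Each choice of $w$ needs $O(n)$ updates, and there are $O(n)$ pairs of groups. In total we make $O(n^3)$ updates to graphs with $O(n^{3/2})$ edges, and we spend $O(n^3)$ time generating them. The running time is $O(n^3\cdot(n^{3/2})^{2/3-\gamma})=O(n^{4-3\gamma/2})$.
\end{proof}

\begin{thebibliography}{HKNS15}
\small

\bibitem[ABZ26]{ABZ26} A.~Amanov, M.~van den Berg, and J.~Zuiddam. Multiplying matrices via polynomials: exposition and barriers. arXiv:2610.30054, 2026.

\bibitem[ACD+26]{ACD26} M.~Abo-Khamis, E.~Chmielewski, A.~Draghici, A.~Kara, and D.~Olteanu. Maintaining queries under updates using heavy-light partitioning of the input relations. arXiv:2605.08397, 2026.

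\bibitem[ADV+25]{ADV25} J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu, and R.~Zhou. More asymmetry yields faster matrix multiplication. In \emph{SODA}, 2025.

\bibitem[AHS25]{AHS25} M.~Abo Khamis, X.~Hu, and D.~Suciu. Fast matrix multiplication meets the submodular width. In \emph{PODS}, 2025.

\bibitem[AS25]{AS25} S.~Assadi and V.~Shah. An improved fully dynamic algorithm for counting 4-cycles in general graphs using fast matrix multiplication. In \emph{PODS}, 2025. arXiv:2504.10748.

\bibitem[AV26]{AV26} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem[AYZ97]{AYZ97} N.~Alon, R.~Yuster, and U.~Zwick. Finding and counting given length cycles. \emph{Algorithmica}, 17(3), 1997.

\bibitem[BCS97]{BCS97} P.~B\"urgisser, M.~Clausen, and M.~A.~Shokrollahi. \emph{Algebraic Complexity Theory}. Springer, 1997.

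\bibitem[BS80]{BS80} J.~L.~Bentley and J.~B.~Saxe. Decomposable searching problems I: Static-to-dynamic transformation. \emph{J.~Algorithms}, 1(4), 1980.

\bibitem[CN85]{CN85} N.~Chiba and T.~Nishizeki. Arboricity and subgraph listing algorithms. \emph{SIAM J.~Comput.}, 14(1), 1985.

\bibitem[DI00]{DI00} C.~Demetrescu and G.~F.~Italiano. Fully dynamic transitive closure: Breaking through the $O(n^2)$ barrier. In \emph{FOCS}, 2000.

\bibitem[HHH22]{HHH22} K.~Hanauer, M.~Henzinger, and Q.~C.~Hua. Fully dynamic four-vertex subgraph counting. In \emph{SAND}, 2022.

\bibitem[HHHS26]{HHHS26} K.~Hanauer, S.~Heck, M.~Henzinger, and L.~Sidl. Fully dynamic triangle and 4-vertex subgraph counting: From theory to practice and back again. arXiv:2610.29776, 2026.

\bibitem[HKNS15]{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. In \emph{STOC}, 2015.

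\bibitem[HLS22]{HLS22} M.~Henzinger, A.~Lincoln, and B.~Saha. The complexity of average-case dynamic subgraph counting. In \emph{SODA}, 2022.

\bibitem[JX22]{JX22} C.~Jin and Y.~Xu. Tight dynamic problem lower bounds from generalized BMM and OMv. In \emph{STOC}, 2022. arXiv:2202.11250.

\bibitem[KNN+20]{KNN20} A.~Kara, H.~Q.~Ngo, M.~Nikolic, D.~Olteanu, and H.~Zhang. Maintaining triangle queries under updates. \emph{ACM Trans.\ Database Syst.}, 45(3), 2020.

\bibitem[MB83]{MB83} D.~W.~Matula and L.~L.~Beck. Smallest-last ordering and clustering and graph coloring algorithms. \emph{J.~ACM}, 30(3), 1983.

\bibitem[Ope26a]{Ope26a} OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, October 2026.

\bibitem[Ope26b]{Ope26b} OpenAI. The matrix multiplication exponent is nine fourths. Preprint, November 2026.

\bibitem[OvL81]{OvL81} M.~H.~Overmars and J.~van Leeuwen. Worst-case optimal insertion and deletion methods for decomposable searching problems. \emph{Inf.\ Process.\ Lett.}, 12(4), 1981.

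\bibitem[San04]{San04} P.~Sankowski. Dynamic transitive closure via dynamic matrix inverse. In \emph{FOCS}, 2004.

\bibitem[Str69]{Str69} V.~Strassen. Gaussian elimination is not optimal. \emph{Numer.\ Math.}, 13, 1969.

\bibitem[Uzn26]{Uzn26} P.~Uzna\'nski. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494, 2026.

\bibitem[WH26]{WH26} Q.~Wang and X.~Hu. Answering conjunctive queries with aggregations under updates. arXiv:2607.23881, 2026.

\bibitem[YZ04]{YZ04} R.~Yuster and U.~Zwick. Detecting short directed cycles using rectangular matrix multiplication and dynamic programming. In \emph{SODA}, 2004.

\end{thebibliography}

\appendix

\section{Verifying the Constraint}\label{app:constraint}

Here we determine which values of $\tau$ satisfy~\eqref{eq:constraint} and derive the bounds on $\rho$.

\begin{claim}\label{clm:exponent}
The equation $\omega(1,\tau,1)=2\tau$ has a unique solution $\tau^*$. It satisfies $1\le\tau^*<2$, and~\eqref{eq:constraint} holds for all $\tau>\tau^*$. Moreover, $\rho\le1-1/\omega$ and $\rho\le(1+2\sqrt2)/7$.
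\end{claim}
\begin{proof}
Padding the inner dimension, and cutting it into blocks, show that
\[
0\le\omega(1,\tau+s,1)-\omega(1,\tau,1)\le s\qquad\text{for all }\tau,s\ge0 .
\]
So $f(\tau)=2\tau-\omega(1,\tau,1)$ is continuous and strictly increasing. We have $f(1)=2-\omega\le0$ and
\[
f(\omega-1)\ge2(\omega-1)-\big(\omega+(\omega-2)\big)=0 .
\]
Hence $f$ has a unique zero $\tau^*$, with $1\le\tau^*\le\omega-1<2$, and $f$ is positive beyond it. Since $\tau/(1+\tau)$ is increasing, $\rho\le(\omega-1)/\omega$.

Finally, let $\tau_0=(1+\sqrt2)/2$. Then $4\tau_0^2-4\tau_0-1=0$, which rearranges to $1+\tau_0+\frac1{4\tau_0}=2\tau_0$. Proposition~\ref{prop:rect} gives $f(\tau_0)\ge0$, so $\tau^*\le\tau_0$ and
\[
\rho\le\frac{\tau_0}{1+\tau_0}=\frac{1+\sqrt2}{3+\sqrt2}=\frac{1+2\sqrt2}{7}=0.546918\ldots\qedhere
\]
\end{proof}

\end{document}
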